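# Canonical labeling of random strings under every permutation group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deciding whether two strings are equivalent under a given permutation group generalizes graph isomorphism and many other equivalence problems, and no polynomial-time algorithm for it is known. Random graphs have been known to be easy since 1979, but results of this kind exist only for particular group actions. In this paper, we prove one for all of them. We give a deterministic polynomial-space algorithm that computes a canonical form and the automorphism group of any string under any permutation group. For every group, its expected time on a uniformly random string is polynomial, with an exponent that does not depend on the group. The expected time remains polynomial on an arbitrary string whose letters are resampled independently with any fixed positive probability. The proof uses the classification of finite simple groups.

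## 1 Introduction

Recognizing when two combinatorial objects differ only by a symmetry is a basic algorithmic task. Luks [21] put it in a general form known as *string isomorphism*. The objects are strings indexed by $n$ positions, and the symmetries form a permutation group $G$ given by generators. Graph isomorphism, the computation of set stabilizers and the affine equivalence of Boolean functions are special cases. When many objects must be compared, one usually wants a *canonical form*, that is, a representative of the orbit that can be computed from any of its members.

In the worst case, Babai solved both problems in quasipolynomial time [2, 3]. Recent preprints of Hajiaghayi and JafariRaviz give time $n^{O(\log n)}$ for string isomorphism [12] and $n^{o(\log n)}$ for graph isomorphism [13]. Polynomial bounds are known for restricted groups, such as those with bounded composition factors [6, 21]. In practice one uses backtracking [18], which is usually fast but has no such guarantee.

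The standard way to explain this gap is to study random inputs. Almost all graphs are easy to canonize [4], and Babai and Kučera [5] canonize all graphs in linear average time. Related results cover random hypergraphs [7], Latin squares [10] and spaces of alternating matrices [19]. Randomly perturbed graphs, in the sense of smoothed analysis [24], are also easy with high probability [1, 9].

Each of these results concerns one explicit family of actions. This leaves the question of whether random strings are easy under *every* group. To our knowledge, nothing better than the worst-case bounds was known for this question, even for uniformly random binary strings. There are two obstacles. A random string can have a very large automorphism group. Moreover, the groups met during a recursion depend on the string, so that the string is no longer random relative to them.

We answer the question positively (Theorem 12). The group is arbitrary, and the letters need only be independent, each being odd with probability between $\varepsilon$ and $1-\varepsilon$. The algorithm is always correct and does not know the distribution. The exponent of its expected time depends only on $\varepsilon$, and we do not try to make it small.

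We use the recursion of Babai and Luks [6], but try only a short list of placements for the blocks of $G$. The list is built so that, once all blocks but one are known, few placements remain possible. The remaining block can then be treated as fresh randomness. Groups close to wreath products need a separate argument, based on an inequality between orbit probabilities and the index of a transitive normal subgroup. Section 2 develops these tools and the algorithm. Section 3 applies it to isomorphism testing and gives examples, and Section 4 lists open problems.

## 2 Canonical labeling in expected polynomial time

### 2.1 Strings, labelings and shortlists

Let $\Omega$ be an ordered set of $n$ points. A *string* is a map $x:\Omega\to\mathbb N$ whose letters have polynomially many bits. Permutations act on the right, with $x^g(\alpha^g)=x(\alpha)$. Strings and permutations are compared lexicographically.

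**Notations.** We write $G_B$ for the setwise stabilizer of $B$. The groups induced on an invariant set $B$ and on a block system $\mathcal B$ are $G^B$ and $G^{\mathcal B}$. A *giant* is an alternating or symmetric group in its natural action. Logarithms are in base two.

The following can be computed in polynomial time from generators [16, 23]:

- orbits, block systems, orders and pointwise stabilizers;
- kernels and preimages for actions, and the socle with its simple factors;
- the least element of a coset, and the intersection of a coset with a normal subgroup of the ambient group;
- all cosets of a subgroup of polynomial index.

The cosets of any normal subgroup can be listed with polynomial delay and space. We represent each coset by its least element. We also replace each generating set by the least coset representatives along the chain of point stabilizers. Every choice made by a subroutine then depends only on the group, and not on how it was given.

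**Definition 1 (canonical labeling).** A *canonical labeling* for $G$ assigns to every string $x$ a nonempty set $\Lambda(x)\subseteq G$ such that $\Lambda(x^g)=g^{-1}\Lambda(x)$ for all $g\in G$, and such that $x^\lambda$ is the same string for all $\lambda\in\Lambda(x)$. That string is the *canonical form* of $x$.

It follows that $\Lambda(x)$ is a coset $\mathrm{Aut}_G(x)\lambda$, and that two strings have the same canonical form exactly when they lie in the same orbit.

**Definition 2 (random string).** Let $0<\varepsilon\le 1/2$. A random string is *$\varepsilon$-random* if its letters are independent and each is odd with probability in $[\varepsilon,1-\varepsilon]$.

Take any string over $\{0,\dots,q-1\}$, $q\ge2$, and resample each letter uniformly with probability $\eta$. The result is $(\eta/3)$-random.

The *parity* of a set of positions is the sum of its letters modulo two. The parities of disjoint nonempty sets again form an $\varepsilon$-random string. The characteristic function of an $\varepsilon$-random bit has modulus at most $\exp(-4\varepsilon\theta^2)$ at $2\pi\theta$, for $|\theta|\le1/2$. By Fourier inversion, a sum $Z$ of $s$ independent such bits satisfies

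$$\max_k\Pr[Z=k]\le(\varepsilon s)^{-1/2}.\tag{1}$$

**Definition 3 (shortlist).** Let $K\le G$. A *shortlist* for $(G,K)$ assigns to every $x$ a nonempty multiset $\mathcal L(x)$ of left cosets of $K$ in $G$, with $\mathcal L(x^g)=g^{-1}\mathcal L(x)$ for all $g\in G$. When $K=1$, we speak of a shortlist for $G$.

**From shortlists to labelings.** Let $\Lambda_K$ be a canonical labeling for $K$. Take the union of the sets $\sigma\Lambda_K(x^\sigma)$ over $\sigma K\in\mathcal L(x)$, and keep the elements $\lambda$ that minimize $x^\lambda$. Each of these sets is independent of the representative $\sigma$, so the result is a canonical labeling for $G$. We call this *combining* over $\mathcal L$.

**From colorings to shortlists.** Let $P$ act faithfully on an ordered set $\Gamma$, and let $\Gamma$ be colored with ordered colors. A permutation $\pi$ of $\Gamma$ is *sorting* if it puts the colors in nondecreasing order. The number $\tau$ of sorting permutations is the product of the factorials of the sizes of the color classes.

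Applying $g\in P$ to the coloring replaces each $\pi$ by $g^{-1}\pi$ and leaves $P\pi$ unchanged. Thus, if the coloring depends equivariantly on the input, the elements

$$\pi\cdot\min(P\pi)^{-1}\in P,\qquad \pi\text{ sorting},\tag{2}$$

form a shortlist for $P$ of size $\tau$.

**Lemma 4.** *Color $m\ge2$ points at random so that, for every $t$, any $t$ disjoint pairs are all monochromatic with probability at most $m^{-5t}$. Then $\mathbb E\tau\le2$.*

*Proof.* Let $\nu$ be the largest number of disjoint monochromatic pairs. A class of size $s$ has $s!\le m^{2\lfloor s/2\rfloor}$, so $\tau\le m^{2\nu}$. Since $\Pr[\nu\ge t]\le m^{2t}m^{-5t}$, we get $\mathbb E\tau\le\sum_{t\ge0}m^{-t}\le2$. ∎

### 2.2 Frames

A frame extracts from a random string either a random graph or a random function on a vector space.

**Definition 5 (frame).** A *frame* for $P\le\mathrm{Sym}(\Delta)$ consists of a subgroup $P_0$, a faithful action of $P_0$ on a set $\Gamma$, and pairwise disjoint nonempty sets $E_a\subseteq\Delta$. These sets are indexed by *addresses* $a$ and satisfy $E_{a^g}=E_a^g$ for $g\in P_0$. There are two kinds.

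- In a *graph frame*, the addresses are the edges of a $P_0$-invariant graph on $\Gamma$. This graph contains all edges between the two sides of some partition $\Gamma=\Gamma_1\cup\Gamma_2$ with $|\Gamma_1|,|\Gamma_2|\ge\lfloor|\Gamma|^{1/12}\rfloor$. The partition need not be invariant.
- In a *linear frame*, $\Gamma$ is a finite vector space, $P_0$ acts linearly, and the addresses are the vectors.

The *index* of the frame is $|P:P_0|$.

The graph case of the next lemma adapts the neighbor-counting method of [5]. The linear case uses a Fourier estimate in the style of Halász [14].

**Lemma 6.** *A frame of index $|\Delta|^{O(1)}$ gives a shortlist for $P$ on binary strings, which can be generated with polynomial delay and space. Its expected size on an $\varepsilon$-random string is $O_\varepsilon(|\Delta|^{O(1)})$.*

*Proof.* Let $y$ be the string. For each coset $\sigma P_0$, let $X(a)$ be the parity of $E_a$ in $y^\sigma$. If $\mathcal L_0$ is a shortlist for $P_0$ on such functions $X$, then the multisets $\sigma\mathcal L_0(X)$ together form a shortlist for $P$. Each $X$ is $\varepsilon$-random, so it suffices to construct $\mathcal L_0$. Put $\gamma=|\Gamma|\le|\Delta|+1$. In the estimates we may assume that $\gamma$ is large in terms of $\varepsilon$.

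*Graph frames.* View $X$ as a graph on $\Gamma$, and let $\kappa=1000$. For $w\in\Gamma^{2\kappa}$, color a vertex $u$ by the set $\{i:w_i=u\}$ together with its number of common neighbors with each $w_i$. Let $\tau_w$ be the number of sorting permutations. The shortlist consists of the elements (2) for all $w$ that minimize $\tau_w$. Its size is at most $\gamma^{2\kappa}\min_w\tau_w$.

Call a tuple of $\kappa$ distinct vertices of $\Gamma_1$ *good* if each member has at least $\varepsilon^\kappa|\Gamma_2|/2$ private neighbors in $\Gamma_2$, meaning neighbors adjacent to no other member. By the Chernoff bound, a tuple fails to be good with probability $\exp(-\Omega_\varepsilon(|\Gamma_2|))$. Disjoint tuples fail independently. Hence all tuples fail with probability at most
$$\exp(-\Omega_\varepsilon(|\Gamma_1||\Gamma_2|))\le 1/\gamma!.$$
The same holds with the sides exchanged. Call $w$ good if it consists of a good tuple of $\Gamma_1$ followed by a good tuple of $\Gamma_2$.

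Fix $w$, expose the edges that meet it, and suppose that it is good. Consider $t$ disjoint pairs of vertices. The members of $w$ have unique colors, so we may assume that the pairs avoid $w$. By symmetry, we may also assume that at least $t/2$ pairs have the form $\{u_k,u'_k\}$ with $u_k\in\Gamma_1$.

Put $s=\lceil\gamma^{1/24}\rceil$. For each $i\le\kappa$, reserve a set $Z_i\subseteq\Gamma_2$ of $s$ private neighbors of $w_i$, outside $w$. There is room for two disjoint reservations, and each of our pairs meets at most one of them. So some reservation avoids at least $t/4$ of the pairs. Keep only these pairs.

Now expose all edges except those between the kept $u_k$ and $\bigcup_iZ_i$. This determines the color of each kept $u'_k$. The $i$-th count of $u_k$ is a constant plus the number of edges from $u_k$ to $Z_i$, and these numbers are independent over $k$ and $i$. By (1), all pairs are monochromatic with probability at most $(\varepsilon s)^{-\kappa t/8}\le\gamma^{-5t}$.

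Lemma 4 gives $\mathbb E[\tau_w\mid w\text{ good}]\le2$. Summing over $w$, and using $\tau_w\le\gamma!$ when no $w$ is good, we obtain $\mathbb E\min_w\tau_w\le2+2\gamma^{2\kappa}$.

*Linear frames.* For $w\in\Gamma^{18}$, color $u\in\Gamma$ by the integers
$$\sum_{z\in\Gamma}X(z)X(z+w_i)X(z+u),\qquad i=1,\dots,18.$$
The shortlist consists of the elements (2) for all $w$ whose coloring is injective. If there is no such $w$, it is the whole group $P_0$.

Let $d$ be the dimension of $\Gamma$ over its prime field $\mathbb F_p$. Since $|P_0|\le\gamma^d$, we may assume $d\ge4$. It suffices to show that all $w$ fail with probability at most $\gamma^{-d}$.

Choose $18d$ vectors $w_i$, any four of which are linearly independent. This can be done greedily because $(18dp)^3<\gamma$. Divide them into $d$ tuples. If all tuples fail, then for each tuple $l$ there are vectors $u_l\ne u'_l$ of the same color, with $u_l\neq0$. Fix one of the at most $\gamma^{2d}$ choices of these vectors. For $i$ in tuple $l$, put $S_i=\{0,w_i,u_l\}$ and $S'_i=\{0,w_i,u'_l\}$. The colors agree exactly when all the polynomials
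$$F_i=\sum_{z\in\Gamma}\Big(\prod_{a\in z+S_i}X(a)-\prod_{a\in z+S'_i}X(a)\Big)$$
vanish. Discard an index $i$ of tuple $l$ in any of the following cases:

1. $u_l=\alpha w_i+\beta w_j$ with $\alpha\ne0$ and $j\ne i$;
2. $u'_l=u_l+w_i$;
3. $u_l=\pm w_j$ with $j\ne i$, and $w_i$ is a difference of two elements of $S_j$ or of $S'_j$.

By linear independence, these cases discard at most two, one and six indices per tuple. So $h\ge9d$ indices remain.

For a remaining $i$, the set $S_i$ has three elements, and its differences are $\pm w_i$, $\pm u_l$ and $\pm(u_l-w_i)$. Cases 1 and 3 exclude that it is a translate of $S_j$ or $S'_j$ with $j\ne i$. A translation carrying $S_i$ or $S'_i$ onto $S_i$ must preserve $\{0,w_i\}$. Comparing the third points and using case 2 leaves only the zero translation of $S_i$. Therefore each monomial on a set $z+S_i$ has coefficient one in $F_i$ and zero in every other $F_j$.

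Let $S$ be the union of all $S_i$ and $S'_i$, so that $|S|\le20d+1$. Greedily choose $\ell\ge\gamma/|S|^4$ points $z_1,\dots,z_\ell$ whose differences avoid $S-S+S-S$. No translate of $S$ meets two of the windows $z_k+S$. Expose $X$ outside the windows. The vector $F\in\mathbb Z^h$ of remaining polynomials becomes a constant plus a sum of independent integer vectors $Y_1,\dots,Y_\ell$, one for each window.

Let $\theta\in[-1/2,1/2]^h$, and let $i$ maximize $|\theta_i|$. Fix all bits of window $k$ except the three on $z_k+S_i$. The alternating sum of the eight possible values of $\theta\cdot Y_k$ is $\pm\theta_i$. Hence two of these values differ by a number at distance at least $|\theta_i|/4$ from $\mathbb Z$. Each of the eight assignments has probability at least $\varepsilon^3$. Using $1-\cos2\pi t\ge8t^2$ for $|t|\le1/2$, and averaging over the fixed bits, we get
$$\big|\mathbb E\exp(2\pi\mathrm i\,\theta\cdot Y_k)\big|\le(1-\varepsilon^6\theta_i^2)^{1/2}\le\exp\Big(-\frac{\varepsilon^6\|\theta\|_2^2}{2h}\Big).$$
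Since $h$ and $|S|$ are $O(\log\gamma)$, Fourier inversion gives
$$\Pr[F=0]\le\Big(\frac{2\pi h}{\varepsilon^6\ell}\Big)^{h/2}\le\gamma^{-h/3}\le\gamma^{-3d}.$$
A union bound over the vectors $u_l,u'_l$ finishes the proof. ∎

We next find frames in primitive groups, using three known results.

- **O'Nan–Scott theorem** [8, Chapter 4]. Let $R$ be the socle of a primitive group and $\omega$ a point. Either $R$ is elementary abelian and regular, or $R=T_1\times\dots\times T_k$ with all $T_i$ isomorphic to one nonabelian simple group $T$. If $k\ge2$, then either $R_\omega=\prod_i(T_i)_\omega$, or the factors fall into transitively permuted classes of size at least two and $R_\omega$ is the product of one full diagonal subgroup per class. With a single class, the degree is $|T|^{k-1}$ and the order is at most $|T|^k|\mathrm{Out}\,T|\,k!$.
- **Liebeck–Shalev theorem** [20]. There is a constant $c_0$ such that an almost simple primitive group of degree $M$ and order above $M^{c_0}$ is *standard*. This means that its socle is alternating and acts on subsets or on partitions into equal parts, or that it is classical in a subspace action. For a simple classical group of large dimension, the point stabilizer then preserves a proper nonzero subspace of the natural module or, for symplectic groups in characteristic two, a quadratic form polarizing to the given form.
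- **Kantor's theorem** [15]. Given a simple permutation group of degree $M$ and order above $M^9$, one can find in deterministic polynomial time its natural action if it is alternating. If it is classical, one can find its natural module, its form and matrices for its elements.

**Lemma 7.** *A primitive group $P$ of degree $M$ that is not a giant has a frame of index $M^{O(1)}$, computable in polynomial time.*

*Proof.* Let $c$ be a sufficiently large absolute constant. If $|P|\le M^c$, take $P_0=1$, $\Gamma=\{0\}$ and $E_0=\Delta$. Assume from now on that $|P|>M^c$, and fix a point $\omega$.

*Abelian socle.* Take $P_0=P_\omega$, $\Gamma=R$ and $E_v=\{\omega^v\}$. This is a linear frame.

*Nonabelian socle with $k\ge2$.* If there are several diagonal classes, let $R_1,\dots,R_r$ be the products of the factors in each class. Otherwise let them be the simple factors. A single class with $k\le4$ would give $|P|\le M^4$, so this does not occur. In all remaining cases, if an element of $R_\omega$ has at most four nontrivial components in $R_1\times\dots\times R_r$, then each component fixes $\omega$.

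Take $P_0=P_\omega$, and let $\Gamma$ be the disjoint union of the $r$ equally large sets $\omega^{R_i}\setminus\{\omega\}$. Join vertices in different sets. For $s\in R_i$ and $t\in R_j$, give the edge $\{\omega^s,\omega^t\}$ the set $\{\omega^{st}\}$. This is well defined and equivariant, and it is injective by the property above. An element of $P_0$ that fixes $\Gamma$ pointwise fixes every $\omega^{s_1\cdots s_r}$ with $s_i\in R_i$, so it is trivial. Finally, the $r\ge2$ sets can be divided into two sides, each containing at least a third of the vertices.

*Socle $\mathrm{Alt}(m)$.* Compute the natural action. The points are identified with subsets or partitions through the orbits or blocks of their stabilizers.

For $k$-subsets with $2\le k<\sqrt m$, let $P_0$ be the pointwise stabilizer of a $(k-2)$-set $D$. Its index is at most $m^k\le M^2$. Use the complete graph on $[m]\setminus D$, with $E_{ij}=\{D\cup\{i,j\}\}$.

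For $\sqrt m\le k\le m/2$, and for partitions, take $P_0=P_\omega$ and $\Gamma=[m]$. Join $i$ and $j$ when $\omega$ separates them, and put $E_{ij}=\{\omega^{(i\,j)}\}$. These points are distinct for subsets, and also for partitions with parts of size at least three. Parts of size two would give $m!\le M^3$, so they do not occur.

*Classical socle $T$.* Let the natural module be $V=\mathbb F_q^d$, and let $\hat T$ be the corresponding group $\mathrm{SL}$, $\mathrm{Sp}$, $\mathrm{SU}$ or $\Omega$. Every nontrivial action of $T$ has degree $q^{\Omega(d)}$ [17, §5.2]. So $|V|$ and $|P:T|$ are $M^{O(1)}$. As $|T|\le q^{d^2}$, the dimension is as large as we wish when $c$ is large.

Pass to a nontrivial primitive action of $T$ on blocks. A frame for that action pulls back to $\Delta$. The action is again standard, and we now let $\omega$ denote one of its points.

Suppose first that the stabilizer of $\omega$ is reducible. Let $U$ be a nonzero invariant subspace of least dimension $k$, found by trying the spans of orbits of vectors. We may assume $k\le d/2$, using the dual module in the linear case. By maximality of the stabilizer, the points correspond to the images of $U$. When there is a form, $U$ is totally singular, nondegenerate, or a nonsingular point. In every case the order formulas [17, §4.1] give $M\ge q^{kd/5}$. Hence $k\le d/100$ when $c$ is large.

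We choose a decomposition $V=W\oplus\Gamma$ with $U\le W$, and a vector $\hat v$ for each $v\in\Gamma$.

- In the linear case, let $W=U$, let $\Gamma$ be any complement, and put $\hat v=v$.
- Otherwise, embed $U$ in a nondegenerate subspace of dimension at most $2k$. Obtain $W$ by adding a hyperbolic pair $e,f$ orthogonal to that subspace, and let $\Gamma=W^\perp$. Put $\hat v=v+e+\xi(v)f$, where $\xi(v)$ makes $\hat v$ singular and depends only on the value of the form at $v$.

Let $P_0$ consist of the elements of $\hat T$ that fix $W$ pointwise and preserve $\Gamma$. This group embeds in $T$ and acts faithfully on $\Gamma$. Its index is at most $q^{2d\dim W}=M^{O(1)}$. Write $U=U'\oplus\langle u\rangle$, and put
$$U_v=U'\oplus\langle u+\hat v\rangle.$$
The map $v\mapsto U_v$ is injective and $P_0$-equivariant.

Each $U_v$ lies in the orbit of $U$. This is clear in the linear case. Otherwise, the map that fixes $U'$ and sends $u$ to $u+\hat v$ is an isometry, and it extends to $V$ by Witt's lemma. Composing with an isometry of $\Gamma$ corrects its determinant and its spinor norm or Dickson invariant, which puts it in $\hat T$. So the sets $E_v=\{U_v\}$ form a linear frame.

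Suppose finally that $\omega$ corresponds to a quadratic form $Q$ with polar form $\mathsf b$. We find $Q$ among the $|V|$ candidates. Take a hyperbolic pair $e,f$ for $Q$. Let $\Gamma=\langle e,f\rangle^\perp$, and let $P_0$ be the stabilizer of $Q$, $e$ and $f$, which has index at most $M|V|^2$ in $T$. The vector $\hat v=v+e+Q(v)f$ is singular. Hence $Q+\mathsf b(\cdot,\hat v)^2$ has the same type as $Q$ and lies in its orbit. These forms are distinct and depend equivariantly on $v$, so they give a linear frame. ∎

### 2.3 Groups that act as giants on their blocks

The next lemma is a version of the row normal form and of the description of kernel orbits used by Hajiaghayi and JafariRaviz [12]. We include a proof for the range of parameters that we need.

It relies on Babai's *Unaffected Stabilizer Theorem* [2]. Let a group of degree at most $n$ map onto $\mathrm{Alt}(k)$, where $k>\max\{8,2+\log n\}$. Call a point *unaffected* if its stabilizer still maps onto $\mathrm{Alt}(k)$. The theorem states that the pointwise stabilizer of all unaffected points also maps onto $\mathrm{Alt}(k)$.

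**Lemma 8.** *There is an absolute constant $n_0\ge2^{12}$ with the following property. Let $G$ be transitive of degree $n\ge n_0$. Let $\mathcal B$ be a system of $m>n^{1/12}$ blocks with $G^{\mathcal B}=\mathrm{Alt}(\mathcal B)$ and kernel $K$.*

*(a) If $K$ is intransitive on each block, then the group induced by $G$ on the $K$-orbits has a frame of index at most $m^{10}$.*

*(b) Otherwise, $\Omega$ can be identified with $B\times[m]$, with the blocks as rows $B\times\{j\}$, so that the following holds. There are subgroups $L\trianglelefteq H=G_B^B$ and $N\trianglelefteq G$ such that*
$$|G:N|=|H:L|,\qquad (L\wr\mathrm{Sym}(m))'\le N\le L\wr\mathrm{Sym}(m).$$

*All these objects can be computed in polynomial time.*

*Proof.* (a) The group $G/K=\mathrm{Alt}(m)$ acts transitively on the $K$-orbits. Their number exceeds $m$ and is less than $m^{12}<\binom m{13}$. By [8, Theorem 5.2A], the stabilizer of a $K$-orbit $C$ lies between the pointwise and setwise stabilizers of a set $D(C)$ of $k\le12$ blocks. This set is the complement of the largest orbit of the stabilizer. We have $k\ge2$, since there are more than $m$ orbits.

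Let $P_0$ fix a $(k-2)$-set $D$ of blocks pointwise. Use the complete graph on $\mathcal B\setminus D$, with $E_{ij}=\{C:D(C)=D\cup\{i,j\}\}$.

(b) The stabilizer of a block $B$ maps onto $\mathrm{Alt}(m-1)$. All points of $B$ are unaffected, because $K$ is transitive on $B$. So the pointwise stabilizer of $B$ also maps onto $\mathrm{Alt}(m-1)$.

Let $F$ be a set of five blocks. Within the preimage of $\mathrm{Alt}(F)$, the pointwise stabilizer of each block outside $F$ is normal and maps onto $\mathrm{Alt}(F)$. If two normal subgroups map onto a perfect group, then so does their commutator, and hence their intersection. Therefore all of $\mathrm{Alt}(F)$ is induced by elements that fix every point outside the blocks of $F$.

Take two such sets $F$ sharing exactly one block $B$, and corresponding elements $g,h$ that both move $B$. Let $s=\prod_{\alpha\in B}(\alpha\ \alpha^g)$. It agrees with $g$ on the support of $h$, so
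$$t=g^{-1}h^{-1}gh=s\,s^h=\prod_{\alpha\in B}(\alpha\ \alpha^g)(\alpha^h\ \alpha^g).$$
Thus $t$ has order three, cycles three blocks $B_1\to B_2\to B_3$, and fixes all other points.

For $j\ge3$, conjugate $t$ by an element that fixes $B_1\cup B_2$ pointwise and sends $B_3$ to $B_j$. Call the result $t_j$. Identify $\alpha\in B_1$ with $\alpha^t\in B_2$ and with $\alpha^{tt_j}\in B_j$. In these coordinates, $t_j$ is the permutation $(1\,2\,j)$ of the rows. The $t_j$ generate the group $S$ of all even permutations of the rows, and $G=K\rtimes S$ with $K\le H^m$.

Let $L=\{k_1:k\in K,\ k_2=1\}$, which is normal in $H$. Take $k\in K$ and rows $i\ne j$. Choose $s\in S$ that fixes a third row and satisfies $(k^s)_i=k_j$. Then $k^{-1}k^s$ has a trivial coordinate, and its $i$-th coordinate is $k_i^{-1}k_j$. Since $S$ is doubly transitive, $k_i^{-1}k_j\in L$. Hence $ks\mapsto k_1L$ is a homomorphism from $G$ onto $H/L$. Its kernel $N$ contains $S$ and lies in $L\wr\mathrm{Sym}(m)$.

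Finally, let $l\in L$, and take $k\in K$ with $k_1=l$ and $k_2=1$. For a suitable cycle $s$ on the first three rows, $k'=k(k^s)^{-1}$ is supported on those rows and has $k'_1=l$. With $s'=(1\,4)(5\,6)$, we get
$$k'(k'^{s'})^{-1}=(l,1,1,l^{-1},1,\dots,1).$$
The $S$-conjugates of these elements generate $\{(l_i):\prod_il_i\in L'\}$. So $N$ contains the kernel of the natural map from $L\wr\mathrm{Sym}(m)$ onto the abelian group $L/L'\times\mathbb Z_2$. Every step above uses only the polynomial-time operations of Section 2.1. ∎

### 2.4 Transitive normal subgroups of large index

For a permutation group $H$, let $\mu(H)$ be the supremum of $\Pr[x\in O]$ over all $\varepsilon$-random strings $x$ and all $H$-orbits $O$ of strings. The number of odd letters is constant on an orbit. If $H$ has degree $b$, then (1) and the parity of this number give

$$\mu(H)\le\min\{(\varepsilon b)^{-1/2},\,1-\varepsilon\}.\tag{3}$$

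Suppose that $H$ is transitive and has a block $B$. Any other block can be moved onto $B$ by an element of $H$, which turns its letters into a string on $B$. The $H_B^B$-orbit of this string is the *type* of the block. In an $\varepsilon$-random string the types are independent, and each takes any given value with probability at most $\mu(H_B^B)$.

The index of a transitive normal subgroup is known to be at most exponential in the degree [11]. We need a bound in terms of $\mu(H)$. One step uses the orbits of a subgroup of coprime order, a device familiar from the generation of transitive groups (see [25]).

**Lemma 9.** *There is $a=a(\varepsilon)\ge1$ such that $\mu(H)\le|H:L|^{-1/a}$ whenever $L$ is a transitive normal subgroup of a permutation group $H$.*

*Proof.* Put $e=-\log\mu(H)$. Let $z$ be the sum of $\log|U|$ over the factors $U$ of a chief series of $H$ that are centralized by $L$. These include all factors above $L$, so $\log|H:L|\le z$. We prove that $z\le ae$. For bounded degree this follows from $e\ge\varepsilon$.

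Choose a system $\mathcal B_0$ of $r_0\ge2$ blocks on which $H$ is primitive, with kernel $K_0$. Let $\mathcal B$ be the system of orbits of $L\cap K_0$. Let $r$ be its number of blocks, $K$ its kernel, and $P=H^{\mathcal B}$. For $B\in\mathcal B$, the group $L_1=(L\cap K_0)^B$ is transitive and normal in $H_1=H_B^B$. Define $e_1$ and $z_1$ for this pair.

Since $[K_0,L]\le L\cap K_0\le K$, the group $K_0^{\mathcal B}$ centralizes the transitive group $L^{\mathcal B}$. It is therefore semiregular, of order at most $r/r_0$.

Call the step *thick* if $H^{\mathcal B_0}$ is a giant, $r_0\ge10$ and $r\le2r_0$. Call it *thin* otherwise. In a thin step,

$$\log|P|=O(r^{2/3}).\tag{4}$$

This is clear for $r_0<10$. For a non-giant it follows from Maróti's bound $|H^{\mathcal B_0}|<50\,r_0^{\sqrt{r_0}}$ [22]. In the remaining case, $L^{\mathcal B}$ is isomorphic to a giant of degree $r_0$. The stabilizer of a block of $\mathcal B_0$ acts transitively on $r/r_0>2$ blocks of $\mathcal B$. This forces $r/r_0\ge r_0-1$, which gives (4).

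Put $\rho=r$ in a thin step and $\rho=8$ in a thick one. We claim that, for an absolute constant $\beta$,

$$e\ge\rho(e_1-\beta),\qquad z\le\rho(z_1+\beta).\tag{5}$$

*The first inequality.* The orbit of a string determines its vector of types up to $P$, so $\mu(H)\le|P|\,\mu(H_1)^r$. This settles thin steps. In a thick step, condition on all but eight types. The orbit then determines the multiset of these eight, so $\mu(H)\le8!\,\mu(H_1)^8$.

*The second inequality.* The chief factors above $K$ contribute at most $\log|P|$ to $z$. In a thick step they contribute at most $2$, because $L$ does not centralize the factor $\mathrm{Alt}(r_0)$.

For the factors inside $K$, take a chief series of $H_1$ through $K^B$, and transport it to every block. For each term inside $K^B$, the elements of $K$ whose restrictions all lie in that term form a normal subgroup of $H$. In this way, each chief factor $A$ of $H_1$ inside $K^B$ gives a section $U$ of $K$. This section embeds $H$-equivariantly in a product $A_1\times\dots\times A_r$ of copies of $A$, and it is trivial or subdirect. It suffices to show that $U$ contributes at most $\rho\log|A|$ if $L_1$ centralizes $A$, and nothing otherwise.

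Suppose that $L_1$ does not centralize $A$. The group $A$ is a direct product of minimal $K$-invariant subgroups that are conjugate under $H_1$. As $L_1$ is normal, it centralizes none of them. Filtering $U$ by coordinates shows that each of its $K$-chief factors is a $K$-chief factor of some $A_j$. So $L\cap K$ centralizes none of these factors, and $U$ contributes nothing.

Suppose that $L_1$ centralizes $A$. In a thin step we use $|U|\le|A|^r$. In a thick step, let $p$ be a prime dividing $|A|$. Some odd integer in $[r_0-3,r_0]$ is prime to $p$. Lift a cycle of that length on $\mathcal B_0$ to $L$, and let $l$ be the $p'$-part of the lift. It has at most eight cycles on $\mathcal B$. An element of $U$ fixed by $l$ is determined by one coordinate per cycle, so $|C_U(l)|\le|A|^8$.

The product of the orders of the chief factors of $U$ centralized by $L$ is at most $|C_U(l)|$. For abelian $A$, this follows from Maschke's theorem. For nonabelian $A$, the subdirect product $U$ is a direct product of simple groups, and its chief factors are represented by direct factors. This proves (5).

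*The induction.* By (3), there is $b_0=b_0(\varepsilon)$ such that $e\ge4\beta$ whenever the degree is at least $b_0$. For these degrees we show that
$$z+2\beta\le a(e-2\beta).$$
If $|B|\ge b_0$, then (5), the induction hypothesis and $\rho\ge2$ give
$$z+2\beta\le\rho(z_1+2\beta)\le a\rho(e_1-2\beta)\le a(e-2\beta).$$
If $|B|<b_0$, then $z+2\beta=O_\varepsilon(\rho)$. We also have $e-2\beta\ge e/2=\Omega_\varepsilon(\rho)$. For bounded $\rho$, this follows from $e\ge4\beta$. For large $\rho$ the step is thin, and $e\ge\varepsilon\rho-O(\rho^{2/3})$ by (3) and (4). A sufficiently large $a$ therefore covers this case too. ∎

### 2.5 Computing a canonical labeling

#### 2.5.1 Definitions and notations

A block system is *coarse* if its number of blocks is between $2$ and $n^{1/12}$. The main function $\mathtt{Canon}(G,x)$ uses four procedures, each of which calls $\mathtt{Canon}$ on smaller domains.

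**Scan.** This is the chain rule of [6]. Let $B_1,\dots,B_m$ be $K$-invariant sets that partition $\Omega$. Start with $K_0=K$ and $\lambda_0=1$. At step $i$, call $\mathtt{Canon}$ on the group $K_{i-1}^{B_i}$ and on the restriction of $x^{\lambda_{i-1}}$ to $B_i$. The preimage of the answer in $K_{i-1}$ is a coset $\sigma_iK_i$. Put $\lambda_i=\lambda_{i-1}\sigma_i$. At the end, return $\lambda_mK_m$.

**Sort.** Let $\mathcal B$ be a block system of a transitive group $G$, with kernel $K$. Color each block by its type, represented by a canonical form obtained in one recursive call. Apply (2) to $G^{\mathcal B}$. This gives a shortlist for $(G,K)$ of size $\tau$. Combine over it, using $\mathtt{Scan}$ along $\mathcal B$.

**Frame.** Here $G^{\mathcal B}$ comes with a frame. Apply Lemma 6 to the string of parities of the blocks. Combine over the resulting shortlist for $(G,K)$, again using $\mathtt{Scan}$.

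**Rows.** This procedure labels under the group $N$ of Lemma 8(b); a corresponding isomorphism test appears in [12]. Put $W=L\wr\mathrm{Sym}(m)$, so that $N\trianglelefteq W$. Call $\mathtt{Canon}$ with the group $L$ on each row, and sort the canonical forms into a string $x^*$. The answers, together with the permutations of equal rows, give the coset $C(x)=\{w\in W:x^w=x^*\}$. Let $\zeta$ be the least element of the coset $C(x)N$. Return $C(x)\zeta^{-1}\cap N$.

#### 2.5.2 Algorithm description

**Algorithm 1:** $\mathtt{Canon}(G,x)$

1. If $n<n_0$, return the set of $g\in G$ that minimize $x^g$.
2. If $G$ is intransitive, return $\mathtt{Scan}$ along its orbits.
3. Choose a system $\mathcal B$ of $m\ge2$ blocks such that $G^{\mathcal B}$ is primitive.
4. If $\mathcal B$ is coarse, return $\mathtt{Sort}(\mathcal B)$.
5. If $G^{\mathcal B}$ is not a giant, return $\mathtt{Frame}(\mathcal B)$, using Lemma 7.
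6. Let $G^+$ be the preimage of $\mathrm{Alt}(\mathcal B)$. If it is intransitive, return $\mathtt{Sort}$ on its two orbits. Otherwise, combine over the at most two cosets of $G^+$, labeling under $G^+$ by Lines 7–9.
7. If the kernel $K$ is intransitive on each block, return $\mathtt{Frame}$ on the $K$-orbits, using Lemma 8(a).
8. Compute $H,L,N$ by Lemma 8(b). If $L$ is intransitive, let $\mathcal D$ be the system of $N$-orbits, and return $\mathtt{Sort}(\mathcal D)$ if $\mathcal D$ is coarse, or $\mathtt{Frame}$ on the cells $B\cap D$ ($B\in\mathcal B$, $D\in\mathcal D$) if it is not.
9. Now $L$ is transitive. Compute the types of the blocks and the number $\tau$. If $\tau\le|H:L|$, finish $\mathtt{Sort}(\mathcal B)$. Otherwise, combine over all cosets of $N$, using $\mathtt{Rows}$.

In Line 8, the $N$-orbits are the sets $O\times[m]$, where $O$ is an orbit of $L$. So the cells are nonempty and form a block system. The group induced on them acts faithfully on $\Gamma=\mathcal B\sqcup\mathcal D$. The cells are the edges of a complete bipartite graph on $\Gamma$ whose sides both exceed $n^{1/12}\ge|\Gamma|^{1/12}$. This is the frame used in that line, and it has index one.

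#### 2.5.3 Analysis

The *cost* of a run is the number of calls plus the total size of the shortlists, over the whole recursion. Only polynomial work is done between consecutive increments of the cost. Let $\Phi(b)$ be the supremum of the expected cost over all groups of degree at most $b$ and all $\varepsilon$-random strings.

The following lemma deals with the dependence of the groups on the string.

**Lemma 10.** *Let $x$ be $\varepsilon$-random, and fix a block system with blocks of size $b$. Suppose that some cosets are processed by $\mathtt{Scan}$ along this system, or by $\mathtt{Rows}$. For a block $B_j$, let $\mathcal M_j$ be a multiset of cosets that is determined by the letters outside $B_j$ and contains all processed cosets. Then the calls that read the letters of $B_j$ have expected total cost at most $\mathbb E|\mathcal M_j|\cdot\Phi(b)$.*

*Proof.* Fix the letters outside $B_j$ and a coset in $\mathcal M_j$, with representative $\sigma$. When $x^\sigma$ is processed, exactly one direct call reads the letters of $B_j$. Its group, and the bijection placing these letters in its domain, depend only on $\sigma$ and on the blocks read earlier. Both are therefore fixed. The call receives an $\varepsilon$-random string and has expected cost at most $\Phi(b)$. Sum this over all of $\mathcal M_j$, including the cosets that are not processed, and average over the fixed letters. ∎

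**Proposition 11.** *Algorithm 1 computes a canonical labeling in polynomial space. Its cost is the same on $x$ and on $x^g$, for every $g\in G$.*

*Proof.* We use induction on the degree. The block systems, frames and coordinates depend only on the group, and the test in Line 9 depends only on the orbit of the string. All combinations are over shortlists. So for correctness it remains to check $\mathtt{Scan}$ and $\mathtt{Rows}$.

In $\mathtt{Scan}$, replace $x$ by $x^k$ with $k\in K$. By induction on $i$, the $i$-th call receives the same group and an equivalent string. The group $K_i$ is the stabilizer in $K_{i-1}$ of the resulting canonical form, so it is unchanged. The coset $\lambda_iK_i$ becomes $k^{-1}\lambda_iK_i$. Moreover, all elements of $\lambda_mK_m$ give the same image of $x$.

In $\mathtt{Rows}$, replacing $x$ by $x^g$ with $g\in N$ preserves $x^*$ and replaces $C(x)$ by $g^{-1}C(x)$. Since $N$ is normal in $W$, the coset $C(x)N$ and its least element $\zeta$ are unchanged. Normality also shows that $C(x)\zeta^{-1}$ meets $N$. All returned elements send $x$ to $(x^*)^{\zeta^{-1}}$.

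In every procedure, the calls for $x$ and for $x^g$ are thus matched so that matched calls have equal groups and equivalent strings. The shortlists also have equal sizes. Hence the costs agree.

Shortlists are generated one element at a time. While combining, we store only the least string found so far and the smallest coset containing the labelings found for it. The recursion has depth at most $n$, so the space is polynomial. ∎

**Theorem 12.** *For every $\varepsilon\in(0,1/2]$ there is a constant $c(\varepsilon)$ with the following property. For every $G\le\mathrm{Sym}(n)$ and every $\varepsilon$-random string $x$, Algorithm 1 computes the canonical form of $x$ and generators of $\mathrm{Aut}_G(x)$ in expected time $O_\varepsilon(n^{c(\varepsilon)})$, after polynomial-time preprocessing of the generators of $G$.*

*Proof.* It suffices to bound $\Phi$. Let $G$ be transitive, with $n$ large in terms of $\varepsilon$. Line 6 at most doubles the work and applies fixed permutations to $x$, which keeps it $\varepsilon$-random.

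For a system of $r$ blocks, let $\tau_j$ be the number of ways to sort the blocks other than $B_j$ by type. It depends only on the letters outside $B_j$, and
$$\tau_j\le\tau\le r\tau_j.$$
For $\mathtt{Sort}$, we obtain a multiset $\mathcal M_j$ of size $r\tau_j$ by sorting the other blocks in all ways, inserting $B_j$ in every position, and applying (2).

*Sorting a coarse system.* The blocks have size $b=n/r\ge n^{11/12}\ge r^{11}$. By (3), a type takes any given value with probability at most $(\varepsilon b)^{-1/2}\le b^{-5/11}\le r^{-5}$. The types are independent, so Lemma 4 gives $\mathbb E\tau\le2$. Counting the calls that compute the types, Lemma 10 bounds the expected cost per block by $(1+2r)\Phi(n/r)$. The expected total is at most $r^6\Phi(n/r)$.

*Using a frame.* The shortlist $\mathcal L$ depends on $B_j$ only through its parity. Let $\mathcal M_j$ be the sum of the two multisets obtained for the two possible parities. Each parity has probability at least $\varepsilon$, so $\mathbb E|\mathcal M_j|\le\mathbb E|\mathcal L|/\varepsilon$. This is polynomial by Lemma 6. Frames are used only on systems of more than $n^{1/12}$ blocks. By Lemma 10, the expected total is at most $n^{O(1)}\Phi(n^{11/12})$.

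*Line 9.* Put $I=|H:L|$. The shortlist has size $\min(\tau,I)$. If $I>m^{5a}$, then Lemma 9 gives $\mu(H)\le m^{-5}$, and Lemma 4 gives $\mathbb E\tau\le2$. Whatever the value of $I$, it follows that
$$\mathbb E\min(\tau,I)\le m^{5a}.$$
The sorting branch can run only if $\tau_j\le I$. For this branch, use the above $\mathcal M_j$ when $\tau_j\le I$, and the empty multiset otherwise. The other branch can run only if $I<m\tau_j$. For that branch, use all $I$ cosets of $N$ when $I<m\tau_j$, and the empty multiset otherwise. Both multisets are determined outside $B_j$ and have size at most $m\min(\tau_j,I)$. By Lemma 10, the expected total is at most $n^{O(a)}\Phi(n^{11/12})$.

Thus, for some $C=C(\varepsilon)$, every transitive group of large degree has expected cost at most $r^6\Phi(n/r)$ for some $r\ge2$, or at most $n^C\Phi(n^{11/12})$.

Now let $G$ be intransitive, with orbits of sizes $n_i$. Each call of $\mathtt{Scan}$ reads letters independent of those read earlier. The expected cost is therefore at most $1+\sum_i\Phi(n_i)$.

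Induction gives $\Phi(n)\le An^{\max\{6,\,12C\}}$, where $A=A(\varepsilon)\ge1$ covers the small degrees. ∎

## 3 Application to isomorphism testing

### 3.1 Comparing a random string with an arbitrary one

In an isomorphism test, only one of the two strings needs to be random.

**Proposition 13.** *There is a deterministic polynomial-space algorithm that computes the coset $\{g\in G:x^g=y\}$ or reports that it is empty. If $x$ is $\varepsilon$-random, its expected time is polynomial for fixed $\varepsilon$, even when $y$ is chosen after seeing $x$.*

*Proof.* Run $\mathtt{Canon}(G,x)$ and record its cost. Then run $\mathtt{Canon}(G,y)$, and stop if this cost is exceeded. By Proposition 11, a stopped run shows that the strings are not equivalent. Different canonical forms show the same. If the forms agree, return $\Lambda(x)\lambda^{-1}$ for any $\lambda\in\Lambda(y)$. The time is at most a polynomial times the cost on $x$. ∎

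### 3.2 Examples

**Example 1.** Subsets of $\Omega$ are binary strings. In any permutation group, the stabilizer and a canonical image of a uniformly random subset can therefore be computed in expected polynomial time. The same holds for an arbitrary subset in which the membership of each point is flipped independently with a fixed probability in $(0,1)$.

**Example 2.** Let $G$ be any subgroup of $\mathrm{AGL}(d,2)$, acting on truth tables. A random or randomly perturbed Boolean function can be canonized, and tested for equivalence with any other function, in expected time $2^{O(d)}$. Enumerating the full group takes time $2^{\Theta(d^2)}$. A recent worst-case algorithm for linear equivalence takes time $2^{O(d^{2-\delta})}$ for a small $\delta>0$ [26].

**Example 3.** Let any group of permutations of $v$ vertices act on the $k$-subsets, where $1\le k<v$ and $k$ may grow with $v$. Randomly perturbed $k$-uniform hypergraphs can be canonized under that group in expected time polynomial in $\binom vk$. For graphs under the full symmetric group, the specialized algorithms are much faster [5] and, with high probability, tolerate much weaker perturbations [1].

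## 4 Conclusion and perspectives

We have shown that one algorithm canonizes random and randomly perturbed strings in expected polynomial time under every permutation group.

The perturbation cannot be made polynomially small without solving the worst-case problem. Suppose that the expected time were polynomial for $\varepsilon=n^{-\delta}$. Pad an instance of degree $b$ with fixed points up to degree $b^{2/\delta}$. The perturbation then leaves the original positions unchanged with probability at least $1/2$. Conditioning on this event would give a Las Vegas polynomial-time algorithm for all instances.

Our exponent depends on $\varepsilon$ only through Lemma 9, and it is open whether time $f(\varepsilon)\,n^{O(1)}$ is possible. We also do not know whether the result extends to a uniformly random *orbit*, whose letters are not independent, or whether the classification of finite simple groups can be avoided.

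## References

1. M. Anastos, M. Kwan, B. Moore. Smoothed analysis for graph isomorphism. arXiv:2410.06095.
2. L. Babai. Graph isomorphism in quasipolynomial time. STOC 2016; arXiv:1512.03547.
3. L. Babai. Canonical form for graphs in quasipolynomial time. STOC 2019.
4. L. Babai, P. Erdős, S. M. Selkow. Random graph isomorphism. *SIAM J. Comput.* 9, 1980.
5. L. Babai, L. Kučera. Canonical labelling of graphs in linear average time. FOCS 1979.
6. L. Babai, E. M. Luks. Canonical labeling of graphs. STOC 1983.
7. D. Chakraborti, A. Frieze, S. Haber, M. Hasabnis. Isomorphism for random $k$-uniform hypergraphs. arXiv:2002.06953.
8. J. D. Dixon, B. Mortimer. *Permutation Groups*. Springer, 1996.
9. J. Gaudio, M. Z. Rácz, A. Sridhar. Average-case and smoothed analysis of graph isomorphism. arXiv:2211.16454.
10. M. J. Gill, A. Mammoliti, I. M. Wanless. Canonical labelling of Latin squares in average-case polynomial time. arXiv:2402.06205.
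11. R. M. Guralnick, A. Maróti, L. Pyber. Normalizers of primitive permutation groups. arXiv:1603.00187.
12. M. Hajiaghayi, M. JafariRaviz. Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions. arXiv:2611.01399.
13. M. Hajiaghayi, M. JafariRaviz. Deterministic graph isomorphism in $n^{o(\log n)}$ time. arXiv:2612.39483.
14. G. Halász. Estimates for the concentration function of combinatorial number theory and probability. *Period. Math. Hungar.* 8, 1977.
15. W. M. Kantor. Sylow's theorem in polynomial time. *J. Comput. System Sci.* 30, 1985.
16. W. M. Kantor, E. M. Luks. Computing in quotient groups. STOC 1990.
17. P. Kleidman, M. Liebeck. *The Subgroup Structure of the Finite Classical Groups*. Cambridge University Press, 1990.
18. J. S. Leon. Permutation group algorithms based on partitions, I. *J. Symbolic Comput.* 12, 1991.
19. Y. Li, Y. Qiao. Linear algebraic analogues of the graph isomorphism problem and the Erdős–Rényi model. FOCS 2017.
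20. M. W. Liebeck, A. Shalev. Simple groups, permutation groups, and probability. *J. Amer. Math. Soc.* 12, 1999.
21. E. M. Luks. Isomorphism of graphs of bounded valence can be tested in polynomial time. *J. Comput. System Sci.* 25, 1982.
22. A. Maróti. On the orders of primitive groups. *J. Algebra* 258, 2002.
23. Á. Seress. *Permutation Group Algorithms*. Cambridge University Press, 2003.
24. D. A. Spielman, S.-H. Teng. Smoothed analysis of algorithms. *J. ACM* 51, 2004.
25. G. M. Tracey. Minimal generation of transitive permutation groups. arXiv:1504.07506.
26. Finite quasigroup isomorphism in $n^{O((\log n)^{1-\varepsilon})}$ time. arXiv:2612.35992.
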